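\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Bet}{\mathrm{B}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{\textbf{Self-similar shock formation across the threshold $\alpha=1/3$\\ for the 1d fractional KdV and fractal Burgers equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stable $C^{1/3}$ shock of the Burgers equation is known to survive dissipation or dispersion of order $2\alpha$ when $\alpha<1/3$. We determine what becomes of it as $\alpha$ crosses $1/3$. For the fractional KdV equation with $1/3<\alpha<1/3+\delta$ it is replaced by a smooth, stable, exactly self-similar solution of the full nonlocal equation, which ends in a cusp $|x|^{1-2\alpha}$. At $\alpha=1/3$ the stable cusp is $|x|^{1/3}|\log|x||^{1/2}$, with a universal coefficient. In both cases the basin of attraction is open in $H^6$ and contains all large multiples of any non-degenerate datum. This solves a problem of Oh and Pasqualotto for $1/3\le\alpha<1/3+\delta$, and the result persists under weak dissipation of the same order. For the fractal Burgers equation the bifurcation has the opposite direction. Exactly self-similar solutions exist for $1/3-\delta<\alpha<1/3$ and appear on the boundary of the basin of the Burgers shock, and for $1/3\le\alpha<1/2$ no solution converges to the stable Burgers profile.
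\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the first singularity of solutions to
\begin{equation}\label{eq:main}
\partial_tu+u\partial_xu+Lu=0,\qquad L=\mu(-\Delta)^{\alpha}+\sigma(-\Delta)^{\alpha-\frac12}\partial_x,\qquad x\in\R,
\end{equation}
where $0<\alpha<1/2$ and $\mu,\sigma\in[0,1]$. We write $\gamma=2\alpha$ for the order of $L$. In physical space,
\begin{equation}\label{eq:kernel}
Lu=K*u',\qquad K(x)=\frac{\mu k_1\sgn x+\sigma k_2}{|x|^{\gamma}},
\end{equation}
with $1/k_1=2\Gamma(1-\gamma)\cos\pi\alpha$ and $1/k_2=2\Gamma(1-\gamma)\sin\pi\alpha$. The choice $(\mu,\sigma)=(1,0)$ gives the \emph{fractal Burgers equation}, and $(\mu,\sigma)=(0,1)$ gives the \emph{fractional KdV equation}. The sign of $\sigma$ can be reversed by $u(x)\mapsto-u(-x)$.

Equation \eqref{eq:main} has one scaling symmetry, whose critical H\"older space is $C^{1-\gamma}$. The function $(T_*-t)^{1/\gamma-1}U(x/(T_*-t)^{1/\gamma})$ is a solution exactly when
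\begin{equation}\label{eq:profile}
\Big(1-\frac1\gamma\Big)U+\Big(\frac y\gamma+U\Big)U'+LU=0.
\end{equation}
This is the analogue of Leray's profile equation for Navier--Stokes. When $L=0$ there is a second scaling, and a generic shock has width $(T_*-t)^{3/2}$ and the profile $\Psi$ defined by $y=-\Psi-\Psi^3$. On such a shock $Lu$ has relative size $(T_*-t)^{1-3\alpha}$. Thus $L$ stops being a perturbation at $\alpha=1/3$.

\subsection{Earlier Work on the Two Equations}
Gradient blowup for the fractal Burgers equation with $\alpha<1/2$ was proved by Alibaud, Droniou and Vovelle \cite{ADV}, by Kiselev, Nazarov and Shterenberg \cite{KNS}, and by Dong, Du and Li \cite{DDL}. For fractional KdV, Castro, C\'ordoba and Gancedo \cite{CCG} proved loss of regularity. Klein and Saut \cite{KS} conjectured from numerics that waves break for all $\alpha<1/2$, and Hur \cite{Hur} proved breaking for $\alpha<1/3$.

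Precise descriptions came later. Following Yang's work on the Burgers--Hilbert equation \cite{Yang}, Chickering, Moreno-Vasquez and Pandya \cite{CMP} found, for $\alpha<1/3$, an open set of fractal Burgers solutions converging to $\Psi$. They observed that their modulation equations break down at $\alpha=1/3$, and they reported numerical evidence of a different stable profile beyond it. Independently, Oh and Pasqualotto \cite{OP} proved stability of $\Psi$ for $\alpha<1/3$ for both equations. They reached every $\alpha<1/2$ with degenerate Burgers profiles, which are unstable, and they left the description of a stable blowup for fractional KdV with $1/3\le\alpha<1/2$ as an open problem. More recent cusp constructions for nonlocal equations \cite{SW,KKS} also take their profiles from a local equation. To our knowledge, the literature contains no description of a stable singularity of \eqref{eq:main} with $\alpha\ge1/3$, and no smooth non-constant solution of \eqref{eq:profile} with sublinear growth.

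\subsection{Similarity Variables and Modulation}
Eggers and Fontelos \cite{EF} survey the use of similarity variables and explain how a neutral mode leads to logarithmic corrections. The linearization at $\Psi$ was studied by Collot, Ghoul and Masmoudi \cite{CGM}. Fixing the modulation functions by pointwise constraints at the steepest point is the method of Buckmaster, Shkoller and Vicol \cite{BSV}, used also in \cite{Yang,CMP,OP}.

We borrow three more ideas. Energy estimates with a singular weight come from Chen, Hou and Huang \cite{CHH} and from Elgindi, Ghoul and Masmoudi \cite{EGM}. Hou, Nguyen and Wang \cite{HNW} derived the logarithmic law for the semilinear heat equation by imposing an extra vanishing condition and following the effective viscosity. Elgindi and Jeong \cite{EJ} obtained profiles for a nonlocal model by deforming an explicit one. What we add is the reduction of \eqref{eq:main} to a scalar equation, uniformly across $\alpha=1/3$, and the computation of the two signs that govern that equation.

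\subsection{Summary of the Results}
\begin{theorem}[Informal statement]
For fractional KdV, and $\alpha$ equal to or slightly larger than $1/3$, an open set of data forms a point shock with a universal profile. For $\alpha>1/3$ the profile solves \eqref{eq:profile}. For $\alpha=1/3$ it is $\Psi$, with a logarithmically corrected width. For fractal Burgers, \eqref{eq:profile} has a smooth unstable solution for $\alpha$ slightly smaller than $1/3$, and $\Psi$ is never the blowup profile when $\alpha\ge1/3$.
\end{theorem}
The precise versions are Theorems \ref{thm:disp} and \ref{thm:diss}.

\paragraph{The Neutral Direction.}
Let $A$ be the slope of the developing shock and $\lambda$ its width. The coupling $\ep=1/(A\lambda^\gamma)$ measures the strength of $L$. It is invariant under the symmetries of \eqref{eq:main}, so modulation cannot remove it. We show that the shape of the solution follows $\ep$, and that in self-similar time, up to transients,
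\[
\frac{d\ep}{ds}=\ep\big(3\alpha-1+q_0\ep+q_1\ep^2+O(\ep^3)\big).
\]
For dissipation $q_0>0$, which gives a repelling equilibrium when $\alpha<1/3$. For dispersion $q_0=0$ by parity, and everything depends on $q_1$. We prove that $q_1<0$, using the fact that $L\Psi$ is an algebraic function at $\alpha=1/3$. This gives an attracting equilibrium when $\alpha>1/3$.

\section{Self-Similar Transformation, Initial Data, and Main Theorems}
Since $\operatorname{Re}L\ge0$, the energy method \cite{Kato} shows that \eqref{eq:main} is locally well posed in $H^n$ for $n\ge2$, with continuous dependence on the data. The $L^2$ norm does not increase, and the solution continues as long as $\norm{\partial_xu}_{L^\infty}$ stays bounded. The same holds if $L$ is multiplied by a continuous function $\nu(t)\ge0$.

Unless stated otherwise, $\gamma\in[0.6,0.7]$ and constants are uniform in $(\gamma,\mu,\sigma)$. We choose three small numbers in the order $\eta$, $\ep_0$, $\delta$. We write $\omega(y)=\jb y^{-1}$.

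\subsection{The Transformation}
Introduce modulation functions $\xi,\kappa\in\R$ and $A,\lambda>0$, and set
\begin{equation}\label{eq:ansatz}
u(x,t)=\kappa+A\lambda\,W(y,s),\qquad y=\frac{x-\xi}{\lambda},\qquad\frac{ds}{dt}=A,\qquad\ep=\frac1{A\lambda^\gamma}.
\end{equation}
Then \eqref{eq:main} becomes
\begin{equation}\label{eq:W}
\partial_sW+(a-b)W+(by+c+W)W'+\ep LW+f=0,
\end{equation}
where $W'=\partial_yW$ and
\begin{equation}\label{eq:rates}
a=\frac{A_s}A,\qquad b=-\frac{\lambda_s}\lambda,\qquad c=\frac{\kappa-\xi_t}{A\lambda},\qquad f=\frac{\kappa_t}{A^2\lambda}.
\end{equation}

\subsubsection{Constraints at the Origin}
We require $W$ to agree with $\Psi$ to third order:
\begin{equation}\label{eq:constraints}
W(0)=0,\qquad W'(0)=-1,\qquad W''(0)=0,\qquad W'''(0)=6.
\end{equation}
Thus $\xi$ is a simple zero of $\partial_x^2u$, and $\kappa,A,\lambda$ are determined by the values of $u,\partial_xu,\partial_x^3u$ there. For $H^6$ solutions these functions are $C^1$ in time. Put $\ell_j=\ell_j(W)=(LW)^{(j)}(0)$. Evaluating \eqref{eq:W} and its first three derivatives at $y=0$ gives
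\begin{equation}\label{eq:mod}
a=1+\ep\ell_1,\qquad b=\frac32+\ep\beta,\qquad c=-\frac{\ep\ell_2}6,\qquad f=c-\ep\ell_0,
\end{equation}
where $\beta=-\frac12\ell_1-\frac1{12}\ell_3+\frac1{72}\ell_2W^{(4)}(0)$. We obtain the autonomous system
\begin{equation}\label{eq:system}
\partial_sW=F_\ep(W):=F_0(W)+\ep G(W),\qquad\ep_s=\ep\big(3\alpha-1+\ep P(W)\big),
\end{equation}
in which
\begin{align}
F_0(W)&=\tfrac12W-(\tfrac32y+W)W',\notag\\
G(W)&=\ell_0-LW+\tfrac16\ell_2(1+W')-(\ell_1-\beta)W-\beta yW',\label{eq:G}\\
P(W)&=\gamma\beta-\ell_1=-\big(1+\tfrac\gamma2\big)\ell_1-\tfrac\gamma{12}\ell_3+\tfrac\gamma{72}\ell_2W^{(4)}(0).\label{eq:P}
\end{align}
We have $F_0(\Psi)=0$. By construction, $F_0(W)$ and $G(W)$ are $O(y^4)$ at the origin whenever \eqref{eq:constraints} holds.

\subsection{The Initial Data}
\subsubsection{Data in Self-Similar Variables}
We use a weak space and a strong space,
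\[
Y=\{w:\ \omega w\in H^5,\ w^{(j)}(0)=0\text{ for }0\le j\le3\},\qquad X=\{w\in Y:\ w'\in H^5\}.
\]
The weight $\rho=(1+3\Psi^2)/\Psi^8$ satisfies $\rho\asymp y^{-8}\jb y^6$ and $|y\rho'|\lesssim\rho$. Define the Hilbert norms
\[
\norm w_Y^2=N_1\int\rho w^2+\norm{\omega w^{(5)}}_{L^2}^2,\qquad\norm w_X^2=N_2\norm w_Y^2+\norm{w'}_{L^2}^2+\norm{w^{(6)}}_{L^2}^2,
\]
where $N_1,N_2$ are absolute constants fixed in Lemma \ref{lem:energy}. If $w$ and its first three derivatives vanish at $0$, Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\int\rho w^2\lesssim\norm{\omega w}_{H^4}^2,\qquad\norm{\omega w}_{H^6}\lesssim\norm{w'}_{H^5}.
\end{equation}
Hence $\norm w_Y\asymp\norm{\omega w}_{H^5}$ and $\norm w_X\asymp\norm{w'}_{H^5}$.

By Lemma \ref{lem:L}, the functionals $\ell_0,\dots,\ell_3$ are bounded on $Y$, so $P(\Psi+\cdot)$ is a continuous quadratic polynomial on $Y$. Since $H^5$ is an algebra, $F_0(\Psi+\cdot)$ and $G(\Psi+\cdot)$ are continuous polynomial maps from $X$ to $Y$. Moreover $G(\Psi)\in X$, by \eqref{eq:psi}.

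Let $\cN=\{\Psi+w:\norm w_X\le\eta\}$. We denote by $\cO$ the set of $u\in H^6$ of the form \eqref{eq:ansatz} with
\[
W-\Psi\in X,\qquad\norm{W-\Psi}_X<\eta,\qquad\ep<\ep_0/2.
\]
It is open in $H^6$ by the implicit function theorem.

\subsubsection{Data in Physical Variables}
We call $u_0\in H^7$ \emph{non-degenerate} if $u_0'$ attains its minimum at exactly one point and $u_0'''>0$ there. These data form an open dense subset of $H^7$.

\subsection{Main Theorems}
A solution $u\in C([0,T_*);H^6)$ \emph{forms a point shock} at $(x_*,T_*)$ if $T_*<\infty$ and, as $t\to T_*$,
\begin{itemize}[nosep]
\item $u(\cdot,t)$ converges uniformly and $\norm{\partial_xu(\cdot,t)}_{L^\infty}\asymp(T_*-t)^{-1}$;
\item $\partial_xu$ stays bounded outside every neighborhood of $x_*$.
\end{itemize}
We then set $u_*=u(x_*,T_*)$ and pass to the frame of the shock:
\[
v(x,t)=u\big(x_*-u_*(T_*-t)+x,\,t\big)-u_*.
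\]
The shock is a \emph{Burgers shock of width $\Lambda(t)$} if $(T_*-t)\Lambda^{-1}v(\Lambda y,t)\to\Psi(y)$ in $C^4_{\rm loc}$. It is \emph{self-similar with profile $U$} if
\[
(T_*-t)^{1-1/\gamma}\,v\big((T_*-t)^{1/\gamma}y,t\big)\to U(y)\ \text{ in }C^4_{\rm loc},\qquad\sup_{t<T_*}\norm{u(\cdot,t)}_{C^{1-\gamma}}<\infty,
\]
and $v(x,T_*)\sim\mp C_\pm|x|^{1-\gamma}$ as $x\to0^\pm$, with constants $C_\pm>0$ that depend only on $(\alpha,\mu,\sigma)$. By an \emph{exact profile} we mean a non-constant solution $U$ of \eqref{eq:profile} with $U'\in H^n$ for all $n$.

\begin{theorem}[Stable shocks for $\alpha\ge1/3$]\label{thm:disp}
There is $\delta>0$ with the following property. Let $\sigma=1$, $0\le\mu<\delta$ and $\frac13\le\alpha<\frac13+\delta$. Then there is an open set $\mathcal B\subset H^6(\R)$ of data whose solutions form a point shock. For every non-degenerate $u_0$, it contains $\theta u_0$ for all sufficiently large $\theta$. Moreover:
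\begin{enumerate}[label=(\roman*)]
\item If $(\alpha,\mu)\ne(\frac13,0)$, there is an exact profile $U$ such that all these shocks are self-similar with profile $U$.
\item If $(\alpha,\mu)=(\frac13,0)$, they are all Burgers shocks of width $(T_*-t)^{3/2}\big(2\fb\,|\log(T_*-t)|\big)^{3/4}$, and
\[
v(x,T_*)\sim-\sqrt{4\fb/3}\;\sgn(x)\,|x|^{1/3}\,\big|\log|x|\big|^{1/2}\qquad(x\to0).
\]
Here $\fb>0$ is the absolute constant given by \eqref{eq:b}.
\end{enumerate}
\end{theorem}

\begin{theorem}[The fractal Burgers equation]\label{thm:diss}
Let $(\mu,\sigma)=(1,0)$.
\begin{enumerate}[label=(\roman*)]
\item There is $\delta>0$ such that an exact profile $U$ exists for every $\frac13-\delta<\alpha<\frac13$.
\item Let $u_0$ be non-degenerate, and let $\alpha<\frac13$ be close enough to $\frac13$, depending on $u_0$. There is $\theta_*\asymp_{u_0}(1-3\alpha)^{-1}$ such that the datum $\theta_*u_0$ gives a point shock that is self-similar with profile $U$. For every $\theta>\theta_*$, the datum $\theta u_0$ gives a Burgers shock of width $C_\theta(T_*-t)^{3/2}$, with $C_\theta>0$.
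\item Let $\frac13\le\alpha<\frac12$, and let $u\in C([0,T_*);H^6)$ be any solution. There are no continuous functions $\xi,\kappa,A,\lambda$ such that, in the variables \eqref{eq:ansatz}, $A\to\infty$ and $\norm{\omega(W-\Psi)}_{H^5}\to0$ as $t\to T_*$.
\end{enumerate}
\end{theorem}

Part (iii) shows that the range $\alpha<1/3$ in \cite{CMP} is sharp, whatever scales are used. Part (ii) gives blowup with bounded critical norm. In contrast, a bound in any H\"older space above $C^{1-\gamma}$ prevents blowup; see \cite{Sil} and the discussion in \cite{OP}.

\section{The Bootstrap: Assumptions and Consequences}
\subsection{Assumptions}
We start from a datum in $\cO$ at $s=0$ and assume
\begin{equation}\label{eq:boot}
W(s)\in\cN,\qquad\ep(s)\le\ep_0\le\eta.
\end{equation}
For small $\eta$ this has the following consequences.
\begin{enumerate}
\item By \eqref{eq:mod},
\begin{equation}\label{eq:ab}
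|a-1|+|b-\tfrac32|+|c|+|f|\le C\ep\le\tfrac1{100}.
\end{equation}
\item We have $|W'-\Psi'|\lesssim\eta\min(|y|^3,1)$ and $1+\Psi'\gtrsim\min(y^2,1)$. So $|W'|\le1$, with equality only at $0$. In particular $A=\norm{\partial_xu}_{L^\infty}$, and the decomposition \eqref{eq:ansatz} is unique.
\item On a bounded interval of $s$, the quantities $|\log A|$ and $|\log\lambda|$ stay bounded. The solution and its decomposition therefore continue until \eqref{eq:boot} fails.
\end{enumerate}

\subsection{Energy Estimates}
\begin{lemma}\label{lem:energy}
The constants $N_1,N_2,\eta$ can be chosen so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item For $0\le\ep\le\eta$ and $W,\widetilde W\in\cN$,
\[
\big(F_\ep(W)-F_\ep(\widetilde W),\,W-\widetilde W\big)_Y\le-\tfrac16\norm{W-\widetilde W}_Y^2.
\]
\item If a continuous curve $W(s)\in\cN$ solves $\partial_sW=F_{\ep(s)}(W)$ with $\ep(s)\in[0,\eta]$ continuous, then
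\[
\frac d{ds}\norm{W-\Psi}_X\le-\tfrac18\norm{W-\Psi}_X+C\ep.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the linear part.} The linearization of $F_0$ at $\Psi$ is
\[
\cA w=\tfrac12w-(\tfrac32y+\Psi)w'-\Psi'w.
\]
Let $w\in X$. Use the coordinate $m=-\Psi(y)$ of Appendix \ref{app:psi}, and write $w=Z/g$ with $g=1+3m^2$. By \eqref{eq:Am} and one integration by parts,
\begin{equation}\label{eq:low}
\int\rho\,w\,\cA w\,dy=\frac12\int\frac{Z(3Z-m\partial_mZ)}{m^8}\,dm=-\frac14\int\rho w^2\,dy.
\end{equation}
Since $|\Psi^{(j)}|\lesssim\omega$ for $j\ge2$,
\[
(\cA w)^{(n)}=-(\tfrac32y+\Psi)w^{(n+1)}+\big(\tfrac{1-3n}2-(n+1)\Psi'\big)w^{(n)}+O\Big(\omega\sum_{j<n}|w^{(j)}|\Big).
\]
When we multiply by $w^{(n)}$ and integrate by parts, the coefficient of $|w^{(n)}|^2$ becomes
\[
\tfrac54-\tfrac{3n}2+(n+\tfrac12)|\Psi'|.
\]
This is at most $-\frac34$ for $n=5$, at most $-\frac54$ for $n=6$, and at most $-\frac14+\frac1{40}+C\omega^2$ for $n=1$. Inserting the weight $\omega^2$ only helps, because $(\frac32y+\Psi)\omega'\le0$. Interpolating the lower derivatives, we get
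\[
\int\omega^2w^{(5)}(\cA w)^{(5)}\le-\tfrac12\norm{\omega w^{(5)}}_{L^2}^2+C\norm{\omega w}_{L^2}^2.
\]
In view of \eqref{eq:low} and $\omega^2\lesssim\rho$, we can fix $N_1$ so that
\begin{equation}\label{eq:coerY}
(\cA w,w)_Y\le-\tfrac15\norm w_Y^2.
\end{equation}
The cases $n=1$ and $n=6$ give
\begin{equation}\label{eq:coerX}
\sum_{n\in\{1,6\}}\int w^{(n)}(\cA w)^{(n)}\le-\tfrac15\sum_{n\in\{1,6\}}\norm{w^{(n)}}_{L^2}^2+C_1\norm w_Y^2.
\end{equation}
We fix $N_2$ so that $N_2/6-C_1\ge N_2/7$. The integrations by parts with $n=6$, here and in Step 3, are used only along solutions, where they are justified by Friedrichs mollification.

\emph{Step 2: proof of (a).} Let $w=W-\widetilde W$. Let $a,b,c,f$ be the numbers \eqref{eq:mod} for $W$, and let $\Delta a,\dots,\Delta f$ be their differences from those for $\widetilde W$. These differences are $O(\ep\norm w_Y)$. From \eqref{eq:W},
\begin{equation}\label{eq:diff}
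F_\ep(W)-F_\ep(\widetilde W)=\cA w-(p+c)w'-\ep Lw+R,
\end{equation}
where $p=(b-\frac32)y+W-\Psi$ and
\[
R=-\big(\widetilde W'-\Psi'+a-b+\tfrac12\big)w-(y\Delta b+\Delta c)\widetilde W'-(\Delta a-\Delta b)\widetilde W-\Delta f.
\]
We have $p(0)=0$, $\norm{p'}_{W^{4,\infty}}\lesssim\eta$ and $\norm{\omega R}_{H^5}\lesssim\eta\norm w_Y$.

Consider first the weight $\rho$. Since $|(\rho p)'|\lesssim\eta\rho$, an integration by parts gives $|\int\rho pww'|\lesssim\eta\int\rho w^2$. The function $R_1=-cw'-\ep Lw+R$ is $O(y^4)$ at the origin, because all other terms in \eqref{eq:diff} are. By \eqref{eq:hardy} and Lemma \ref{lem:L},
\[
\Big(\int\rho R_1^2\Big)^{1/2}\lesssim\norm{\omega R_1}_{H^4}\lesssim\eta\norm w_Y.
\]
Now consider five derivatives. The Leibniz rule, one integration by parts and the bound $|(\omega^2(p+c))'|\lesssim\eta\omega^2$ show that $(p+c)w'$ contributes $O(\eta\norm w_Y^2)$. So does $R$. Finally, $\operatorname{Re}L\ge0$ and the commutator bound in Lemma \ref{lem:L} give
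\[
-\ep\int\omega^2w^{(5)}Lw^{(5)}\le C\ep\norm{\omega w^{(5)}}_{L^2}^2.
\]
Together with \eqref{eq:coerY}, this proves (a) for small $\eta$.

\emph{Step 3: proof of (b).} Take $\widetilde W=\Psi$. Then $\partial_sw$ equals the right side of \eqref{eq:diff} plus $\ep G(\Psi)$. In this case $\norm{R'}_{H^5}\lesssim\ep\norm w_X$, because $\Psi'$ and $y\Psi''$ lie in every $H^n$. For $n=1,6$ we have $\int w^{(n)}Lw^{(n)}\ge0$. Since $p'=b-\frac32+w'$, we also have
\[
\Big|\int w^{(n)}\big((p+c)w'\big)^{(n)}\Big|\lesssim\eta\norm w_X^2.
\]
Combining these bounds with (a) and \eqref{eq:coerX} yields
\[
\frac12\frac d{ds}\norm w_X^2\le-\big(\tfrac17-C\eta\big)\norm w_X^2+C\ep\norm w_X.\qedhere
\]
\end{proof}

We take $\ep_0$ so small that $8C\ep_0<\eta$ in (b). Then $\norm{W-\Psi}_X<\eta$ persists as long as $\ep\le\ep_0$. This closes the first half of \eqref{eq:boot}.

\subsection{Steady States at Frozen Coupling}
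\begin{lemma}\label{lem:steady}
For $0\le\ep\le\ep_0$, the map $F_\ep$ has exactly one zero $W_\ep$ in $\cN$. It satisfies $\norm{W_\ep-\Psi}_X\lesssim\ep$, and $W_\ep'\in H^n$ for all $n$.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:energy}(a). For existence we solve $\partial_sW=F_\ep(W)$ with $\ep$ held constant. This is the renormalized form of
\[
\partial_tu+u\partial_xu+\nu Lu=0,\qquad\nu=\ep A\lambda^\gamma,
\]
and $\nu$ is a locally Lipschitz function of $u\in H^5$. For prescribed coefficients $\nu(t),\tilde\nu(t)\ge0$ and a common smooth datum, the energy method gives $\norm{u-\tilde u}_{H^5}\lesssim\int_0^t|\nu-\tilde\nu|$. A contraction argument in $\nu$ therefore yields a smooth local solution.

Take the datum $\chi(x/M)\Psi(x)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. It is within $O(M^{-1/6})$ of $\Psi$ in $X$. For large $M$, Lemma \ref{lem:energy}(b) keeps $W$ in the interior of $\cN$ for all $s\ge0$, and $\limsup_{s\to\infty}\norm{W-\Psi}_X\lesssim\ep$. For $n\ge7$, \eqref{eq:W} gives
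\[
\frac d{ds}\norm{W^{(n)}}_{L^2}\le\big(-a-(n-\tfrac32)b+n+\tfrac12\big)\norm{W^{(n)}}_{L^2}+C_n\norm{W'}_{H^{n-2}}^2.
\]
The coefficient is at most $-1$, by \eqref{eq:ab}. By induction, $W'$ is bounded in every $H^n$, uniformly in $s$.

Apply Lemma \ref{lem:energy}(a) to $W(s+\tau)$ and $W(s)$, divide by $\tau$, and let $\tau\to0$. This gives $\norm{\partial_sW(s)}_Y\le e^{-s/6}\norm{\partial_sW(0)}_Y$. Hence $W(s)$ converges in $\Psi+Y$. The limit $W_\ep$ inherits the bounds above by weak compactness, and $F_\ep(W_\ep)=\lim F_\ep(W(s))=0$ pointwise.
\end{proof}

\begin{lemma}\label{lem:expand}
There is a unique $\Psi_1\in X$ with $\cA\Psi_1=-G(\Psi)$. For $0\le\ep'\le\ep\le\ep_0$,
\begin{equation}\label{eq:expand}
\norm{W_\ep-W_{\ep'}-(\ep-\ep')\Psi_1}_Y\lesssim\ep(\ep-\ep').
\end{equation}
The numbers $q_0=P(\Psi)$ and $q_1=DP(\Psi)\Psi_1$ are continuous in $(\gamma,\mu,\sigma)$, and
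\begin{equation}\label{eq:Q}
P(W_\ep)-P(W_{\ep'})=(\ep-\ep')\big(q_1+O(\ep)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $0=F_\ep(W_\ep)=\cA(W_\ep-\Psi)+\ep G(\Psi)+O_Y(\ep^2)$. Any weak limit in $X$ of $(W_\ep-\Psi)/\ep$ as $\ep\to0$ is thus a solution $\Psi_1$, and $\norm{\Psi_1}_X\lesssim1$. It is unique by \eqref{eq:coerY}.

For small $\ep_0$, the function $\widetilde W=W_{\ep'}+(\ep-\ep')\Psi_1$ lies in $\cN$. Since $F_0$ and $G$ are polynomial,
\[
F_\ep(\widetilde W)=F_\ep(\widetilde W)-F_{\ep'}(W_{\ep'})=(\ep-\ep')\big(\cA\Psi_1+G(\Psi)+O_Y(\ep)\big).
\]
Lemma \ref{lem:energy}(a), applied to $W_\ep$ and $\widetilde W$, gives \eqref{eq:expand}, and \eqref{eq:Q} follows.

For fixed $w$ with $w'\in H^{n+1}$, the function $Lw'\in H^n$ depends continuously on $(\gamma,\mu,\sigma)$. Hence $G(\Psi)\in X$ is continuous in the parameters, and so is $\Psi_1\in Y$ by \eqref{eq:coerY}. As the $\ell_j$ are uniformly bounded on $Y$, the numbers $q_0$ and $q_1$ are continuous.
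\end{proof}

\section{The Bootstrap: Closing the Estimate on the Coupling}
\subsection{The Reduced Equation}\label{sec:reduced}
For $0<\ep\le\ep_0$ define
\[
h(\ep)=\frac{3\alpha-1}\ep+P(W_\ep).
\]
Each zero of $h$ gives an exact profile. To see this, evaluate $a,b,c,f$ at $(W_\ep,\ep)$ and put
\begin{equation}\label{eq:hat}
\hat\kappa_\ep=\frac f{a-b},\qquad\hat\xi_\ep=\frac{c-\hat\kappa_\ep}b,\qquad\widehat W_\ep(y)=\hat\kappa_\ep+W_\ep(y-\hat\xi_\ep).
\end{equation}
Then $(a-b)\widehat W_\ep+(by+\widehat W_\ep)\widehat W_\ep'+\ep L\widehat W_\ep=0$. If $h(\ep_*)=0$, then $\gamma b=a$ at $\ep=\ep_*$. Consequently
\begin{equation}\label{eq:U}
U(y)=\frac\vartheta a\,\widehat W_{\ep_*}\Big(\frac y\vartheta\Big),\qquad\vartheta=\Big(\frac a{\ep_*}\Big)^{1/\gamma},
\end{equation}
solves \eqref{eq:profile}.

Now take a solution of \eqref{eq:system} satisfying \eqref{eq:boot}, and set
\[
r=1/\ep,\qquad d=\norm{W-W_\ep}_Y.
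\]
By \eqref{eq:system}, $|r_s+h(\ep)|\le C_0d$. The curve $\ep\mapsto W_\ep$ is Lipschitz in $Y$, so Lemma \ref{lem:energy}(a) gives, for almost every $s$,
\begin{equation}\label{eq:d}
d_s\le-\tfrac16d+C|\ep_s|\le-\tfrac18d+C\ep^2|h(\ep)|.
\end{equation}
Put $D=8(C_0+1)d$. It is bounded by a constant $D_0$ that does not depend on $\ep_0$. For small $\ep_0$ we have $D_0<1/\ep_0$ and
\begin{equation}\label{eq:reduced}
|r_s+h(\ep)|\le C_0d,\qquad D_s\le-(C_0+1)d+\tfrac12|h(\ep)|.
\end{equation}

\subsection{The Two Signs}
\begin{lemma}\label{lem:q0}
We have $q_0=\mu\,\bar q(\gamma)$, where $\bar q$ is continuous and $\bar q(2/3)=1/\Gamma(1/3)>0$.
\end{lemma}

\begin{proof}
The number $q_0$ is linear in $(\mu,\sigma)$. The dispersive part of $L\Psi$ is even and $\Psi^{(4)}(0)=0$, so $\sigma$ does not contribute to \eqref{eq:P}. Let $(\gamma,\mu,\sigma)=(\frac23,1,0)$. Then $K'=-\frac23k_1|x|^{-5/3}$ and $K'''=-\frac{80}{27}k_1|x|^{-11/3}$ as homogeneous distributions. By \eqref{eq:beta},
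\[
\ell_1(\Psi)=\tfrac23k_1\Bet(-\tfrac13,2)=-3k_1,\qquad\ell_3(\Psi)=\tfrac{80}{27}k_1\Bet(-\tfrac43,5)=54k_1.
\]
Thus $q_0=-\frac43\ell_1-\frac1{18}\ell_3=4k_1-3k_1=1/\Gamma(1/3)$.
\end{proof}

\begin{lemma}\label{lem:q1}
For $(\gamma,\mu,\sigma)=(\frac23,0,1)$, the number $\fb:=-q_1$ is positive.
\end{lemma}

\begin{proof}
\emph{Step 1: the corrector.} Let $J=k_2\Bet(\frac16,\frac12)>0$. By Lemma \ref{lem:cubic},
\[
L\Psi=-J\big(1+\tfrac{27}4y^2\big)^{-1/6}.
\]
So at $W=\Psi$ we have $\ell_0=-J$, $\ell_2=\frac94J$ and $\ell_1=\ell_3=\beta=0$. With $y=m+m^3$ and $g=1+3m^2$, one checks that $1+\frac{27}4y^2=g^2(1+\frac34m^2)$. Therefore \eqref{eq:G} gives
\[
g\,G(\Psi)=J\big(\phi(m^2)-1-\tfrac{15}8m^2\big),\qquad\phi(z)=(1+3z)^{2/3}\big(1+\tfrac34z\big)^{-1/6}.
\]
Here $\phi(0)=1$, $\phi'(0)=\frac{15}8$ and $\phi''(0)=-\frac{153}{64}$. Write $\Psi_1=Z/g$. By \eqref{eq:Am}, $m\partial_mZ-3Z=2gG(\Psi)$. Since $Z=O(m^4)$ at the origin,
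\begin{equation}\label{eq:Z}
Z(m)=2Jm^3\int_0^m\frac{\phi(n^2)-1-\frac{15}8n^2}{n^4}\,dn.
\end{equation}
In particular $Z$ is even and $\Psi_1^{(4)}(0)=-24\cdot\frac{153}{64}J$.

\emph{Step 2: a lower bound for $Z$.} For $z\ge0$ let $p_1=3/(1+3z)$ and $p_2=3/(4+3z)$, so that $p_1>p_2>0$. Then
\[
216\,\phi'''/\phi=64p_1^3+24p_1^2p_2+84p_1p_2^2-91p_2^3>0.
\]
By Taylor's formula, the integrand in \eqref{eq:Z} is at least $\frac12\phi''(0)$. Hence
\begin{equation}\label{eq:Zlow}
Z(m)\ge-\tfrac{153}{64}Jm^4\qquad\text{for all }m\in\R.
\end{equation}

\emph{Step 3: the coefficient.} By \eqref{eq:P} and $\Psi^{(4)}(0)=0$,
\[
q_1=-\tfrac43\ell_1(\Psi_1)-\tfrac1{18}\ell_3(\Psi_1)+\tfrac1{108}\ell_2(\Psi)\Psi_1^{(4)}(0).
\]
As $\Psi_1=O(y^4)$ at the origin, we may integrate by parts to get the absolutely convergent integrals $\ell_1(\Psi_1)=\int K''\Psi_1\,dy$ and $\ell_3(\Psi_1)=\int K^{(4)}\Psi_1\,dy$. Here $K''=\frac{10}9k_2|y|^{-8/3}$, $K^{(4)}=\frac{880}{81}k_2|y|^{-14/3}$ and $\Psi_1\,dy=Z\,dm$. Thus
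\begin{equation}\label{eq:b}
\fb=\frac{153}{128}J^2+k_2\int_\R\Big(\frac{40}{27}|m+m^3|^{-8/3}+\frac{440}{729}|m+m^3|^{-14/3}\Big)Z(m)\,dm.
\end{equation}
Insert \eqref{eq:Zlow} and apply \eqref{eq:beta} with $j=2$. The two Beta values that appear are
\[
\Bet(\tfrac76,\tfrac32)=\tfrac3{40}\Bet(\tfrac16,\tfrac12),\qquad\Bet(\tfrac16,\tfrac92)=\tfrac{1701}{2816}\Bet(\tfrac16,\tfrac12).
\]
We conclude that
\[
\fb\ge\frac{153}{64}J^2\Big(\frac12-\frac19-\frac{35}{96}\Big)=\frac{119}{2048}J^2>0.\qedhere
\]
\end{proof}

\subsection{Closure in the Dispersive Case}
\begin{lemma}\label{lem:closure}
Let the parameters be as in Theorem \ref{thm:disp}. Every solution starting in $\cO$ satisfies \eqref{eq:boot} for all $s\ge0$, and $d\to0$. If $(\alpha,\mu)\ne(\frac13,0)$, then $h$ has a unique zero $\ep_*$ in $(0,\ep_0]$, and $\ep\to\ep_*$. If $(\alpha,\mu)=(\frac13,0)$, then $\ep\sim(2\fb s)^{-1/2}$.
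\end{lemma}

\begin{proof}
For small $\delta$ we have $q_1\le-\fb/2$ and $0\le q_0\lesssim\delta$. By \eqref{eq:Q} and $3\alpha-1\ge0$, all difference quotients of $h$ are at most $-\fb/4$. Decreasing $\delta$, we also get $h<0$ on $[\ep_0/2,\ep_0]$.

Wherever $h(\ep)<0$, \eqref{eq:reduced} gives
\begin{equation}\label{eq:rD}
(r-D)_s\ge\tfrac12|h(\ep)|.
\end{equation}
Since $0\le D<1/\ep_0$, the function $r$ cannot fall from $2/\ep_0$ to $1/\ep_0$. This closes the second half of \eqref{eq:boot}.

Suppose $(\alpha,\mu)\ne(\frac13,0)$. Then $h(0^+)>0$ by Lemma \ref{lem:q0}, so $h$ has a unique zero $\ep_*=1/r_*$, and $h(\ep)$ has the sign of $r-r_*$. By \eqref{eq:reduced},
\[
\big(|r-r_*|+D\big)_s\le-\tfrac12|h(\ep)|-d.
\]
In particular $r$ is bounded, so $|h(\ep)|$ is at least a positive multiple of $|r-r_*|$. Hence $|r-r_*|+D$ decays exponentially.

Suppose $(\alpha,\mu)=(\frac13,0)$. Then $h(\ep)=-\fb\ep+O(\ep^2)$, and \eqref{eq:rD} forces $r\to\infty$. By \eqref{eq:system}, $\ep_s/\ep\to0$. Now \eqref{eq:d} gives $(d/\ep^3)_s\le-\frac1{16}d/\ep^3+C$ for large $s$, so $d=O(\ep^3)$. Therefore $(r^2)_s=2\fb+O(\ep)$, and $r^2\sim2\fb s$.
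\end{proof}

\section{Proof of the Theorems}
\subsection{Return to Physical Variables}
\begin{lemma}\label{lem:physical}
Suppose that \eqref{eq:boot} holds for all $s\ge0$, that $\ep\to\ep_*\ge0$, and that $\norm{W-W_{\ep_*}}_Y\to0$. Then $u$ forms a point shock, and $A(T_*-t)\to1/a_*$ with $a_*=\lim a$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item If $t\le t'<T_*$ and $|x-x'|\le\lambda(t)$, then $|u(x,t')-u(x',t')|\lesssim A(t)\lambda(t)$.
\item $v(\lambda y,t)/(A\lambda)\to\widehat W_{\ep_*}(y)$ in $C^4_{\rm loc}$.
\item There are continuous functions $x_\pm(t)\sim\pm\mathsf p_\pm\lambda(t)$ with $v(x_\pm(t),T_*)\sim\mp\mathsf q_\pm A(t)\lambda(t)$. The constants $\mathsf p_\pm,\mathsf q_\pm$ equal $1+O(\ep_*)$ and depend only on $\ep_*$ and $(\alpha,\mu,\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T_*-t=\int_s^\infty A^{-1}ds'$. By \eqref{eq:rates} and \eqref{eq:ab}, $T_*$ is finite, $A(T_*-t)\in[\frac12,2]$, and $A(T_*-t)\to1/a_*$. Also $(\log A\lambda)_s\le-\frac25$. Lemma \ref{lem:L} gives $\norm{Lu}_{L^\infty}\lesssim\ep A^2\lambda$. With $\bar\ep(s)=\sup_{s'\ge s}\ep(s')$, it follows that
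\[
\int_t^{T_*}\norm{Lu}_{L^\infty}\,dt'\lesssim\bar\ep A\lambda.
\]

\emph{Step 1: trajectories and (a).} Let $\Phi$ be the characteristic through $\xi+\lambda y$ at time $t$, so that $\dot\Phi=u$ and $\ddot\Phi=-Lu$. For $t\le t'<T_*$,
\begin{equation}\label{eq:char}
\begin{aligned}
u(\Phi(t'),t')&=\kappa+A\lambda\big(W(y)+O(\bar\ep)\big),\\
\Phi(t')&=\xi+\kappa(t'-t)+\lambda\big(y+A(t'-t)W(y)+O(\bar\ep)\big),
\end{aligned}
\end{equation}
where $W$ and the modulation functions are taken at time $t$. Suppose that the characteristics with labels $y,y'$ are within $\lambda(t)$ of each other at time $t'$. Since $|W(y)-W(y')|\lesssim|y-y'|^{1/2}$, the second line gives $|y-y'|\lesssim1$. The first line then gives (a).

Thus $u$ is bounded and uniformly equicontinuous in $x$. After time $t$, characteristics move by $O(T_*-t)$ and $u$ changes along them by $O(A\lambda)$. Hence $u(\cdot,t)$ converges uniformly.

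\emph{Step 2: proof of (b).} We have $|\kappa_t|\lesssim\ep A^2\lambda$ and $|\xi_t-\kappa|\lesssim\ep A\lambda$. So $\xi\to x_*$ and $\kappa\to u_*=u(x_*,T_*)$, and the quantities
\[
\hat\kappa=\frac{\kappa-u_*}{A\lambda},\qquad\hat\xi=\frac{\xi-x_*+u_*(T_*-t)}\lambda
\]
are $O(\bar\ep)$. They solve $\hat\kappa_s=(b-a)\hat\kappa+f$ and $\hat\xi_s=b\hat\xi+\hat\kappa-c$. The coefficients converge, and $b-a$ and $b$ have positive limits. Integrating from $s=\infty$, we find that these bounded solutions tend to the values $\hat\kappa_{\ep_*},\hat\xi_{\ep_*}$ in \eqref{eq:hat}. Since $v(\lambda y,t)=A\lambda\big(\hat\kappa+W(y-\hat\xi)\big)$, this proves (b).

\emph{Step 3: proof of (c).} Take $y=\pm2$ and $t'\to T_*$ in \eqref{eq:char}, and put $x_\pm(t)=\Phi(T_*)-x_*$. The two error terms in \eqref{eq:char} become
\[
-\int_0^\infty I_s(\tau)\,d\tau\qquad\text{and}\qquad-\int_0^\infty A(s)\big(T_*-t(s+\tau)\big)I_s(\tau)\,d\tau,
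\]
where
\[
I_s(\tau)=\frac{(\ep A\lambda)(s+\tau)}{(A\lambda)(s)}\,(LW)\big(\mathsf y(\tau),s+\tau\big),\qquad\frac{d\mathsf y}{d\tau}=b\mathsf y+c+W(\mathsf y),\quad\mathsf y(0)=\pm2.
\]
The coefficients of this differential equation are taken at time $s+\tau$. As $s\to\infty$, the functions $W$ and $LW$ converge locally uniformly, and $W$ stays $1$-Lipschitz. So both integrands converge for each $\tau$, to limits determined by $\ep_*$. They are dominated by $C\bar\ep e^{-2\tau/5}$, and therefore the two errors have limits of size $O(\ep_*)$. Since $\xi+\kappa(T_*-t)-x_*=\lambda(\hat\xi+A(T_*-t)\hat\kappa)$ and $\Psi(\pm2)=\mp1$, (c) follows.

\emph{Step 4: the singular point is unique.} Fix $\varrho>0$. Choose smooth cutoffs $\chi_1,\chi_2,\chi_3$ that vanish for $|x-x_*|\le\varrho$ and equal $1$ for $|x-x_*|\ge2\varrho$, with $\chi_j=1$ near $\operatorname{supp}\chi_{j+1}$. Put $n_j=\norm{\chi_j\partial_x^2u}_{L^2}$. Constants in this step may depend on $\varrho$ and $u$.

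The kernel of $[L,\chi_{j+1}]$ is $O(\min(|x-x'|^{-\gamma},|x-x'|^{-1-\gamma}))$, so this operator is bounded on $L^2$. On $(1-\chi_j)\partial_x^2u$ it acts with separated supports, and two integrations by parts bound the result by $C\norm u_{L^2}$. The energy estimate for $\chi_{j+1}\partial_x^2u$ is therefore
\begin{equation}\label{eq:local}
\frac{dn_{j+1}}{dt}\le\tfrac52\norm{\partial_xu}_{L^\infty(\operatorname{supp}\chi_{j+1})}\,n_{j+1}+C(1+n_j).
\end{equation}
On $|x-x_*|\ge\varrho$ we have $|y|\to\infty$, so $|W'|$ is eventually at most an absolute constant times $\eta$. For small $\eta$, the coefficient of $n_{j+1}$ is then at most $\frac14(T_*-t)^{-1}$. By \eqref{eq:ab}, $n_1\lesssim A\lambda^{-1/2}\lesssim(T_*-t)^{-9/5}$, and \eqref{eq:local} gives $n_2\lesssim(T_*-t)^{-4/5}$. On $\operatorname{supp}\chi_3$ we now have $|\partial_xu|\lesssim1+n_2$, which is integrable in time. A second use of \eqref{eq:local} bounds $n_3$, and hence bounds $\partial_xu$ on $|x-x_*|\ge2\varrho$.
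\end{proof}

\subsection{H\"older Bounds and the Final Cusp}
\begin{lemma}\label{lem:selfsim}
In Lemma \ref{lem:physical}, suppose that $\ep_*>0$ and $h(\ep_*)=0$. Then the shock is self-similar with the profile \eqref{eq:U}. If instead $\ep_*=0$, it is a Burgers shock of width $\Lambda$ for any $\Lambda\sim\lambda$.
\end{lemma}

\begin{proof}
If $\ep_*=0$, then $a_*=1$ and $\widehat W_0=\Psi$, so (b) gives the claim. Let $\ep_*>0$. Then $\lambda=(A\ep)^{-1/\gamma}\sim\vartheta(T_*-t)^{1/\gamma}$, and (b) gives convergence to $U$. Also $A\lambda\sim\lambda^{1-\gamma}/\ep_*$.

Consider the $C^{1-\gamma}$ bound at time $t'$. For distances below $\lambda(t')$ it follows from $|\partial_xu|\le A$. For distances between $\lambda(t')$ and the initial value of $\lambda$, it follows from (a) with $\lambda(t)=|x-x'|$. For larger distances it follows from the boundedness of $u$.

Finally, $x_\pm(t)$ is continuous and tends to $0$, so it covers a one-sided neighborhood of $0$. Thus (c) gives the cusp, with $C_\pm=\mathsf q_\pm\mathsf p_\pm^{\gamma-1}/\ep_*$.
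\end{proof}

\subsection{Large Non-Degenerate Data}
\begin{lemma}\label{lem:large}
Let $u_0$ be non-degenerate. There are $t_1,\theta_0>0$ such that, for $\theta\ge\theta_0$, the solution with datum $\theta u_0$ belongs to $\cO$ at time $t_1/\theta$, with $\ep\asymp1/\theta$. All constants depend only on $u_0$.
\end{lemma}

\begin{proof}
Let $\bar u$ be the solution of the inviscid Burgers equation with datum $u_0$. We first show that its renormalization tends to $\Psi$ in $X$ at the blowup time. By the inviscid symmetries we may assume that $u_0$ satisfies \eqref{eq:constraints}, with $u_0'\in H^6$ and $1+u_0'(\zeta)\asymp\min(\zeta^2,1)$. With $\tau=1-t$ we then have $\xi=\kappa=0$, $A=1/\tau$ and $\lambda=\tau^{3/2}$.

Label the characteristics by their initial points $\zeta=\tau^{1/2}m$. Then
\[
\frac{dy}{dm}=g_\tau(m):=\frac{1+tu_0'(\tau^{1/2}m)}\tau,\qquad W'=\frac{u_0'(\tau^{1/2}m)}{g_\tau(m)},
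\]
and $g_\tau\to1+3m^2$ in $C^5_{\rm loc}$. Let $1\le n\le6$.

For $|\zeta|\le1$ and $t\ge\frac12$ we have $g_\tau\asymp\jb m^2$ and $|\partial_m^jg_\tau|\lesssim g_\tau$ for $j\le5$. Hence $|W^{(n)}|^2g_\tau\lesssim\jb m^{-2}$ there. For $|\zeta|\ge1$ the Jacobian $1+tu_0'$ is bounded below, so this region contributes $O(1)$ to $\norm{\partial_x^n\bar u}_{L^2}^2$ and $O(\tau^{3n-5/2})$ to $\norm{W^{(n)}}_{L^2}^2$. By dominated convergence, $\norm{W^{(n)}}_{L^2}\to\norm{\Psi^{(n)}}_{L^2}$. Since also $W\to\Psi$ locally uniformly, $W'\to\Psi'$ strongly in $H^5$.

Return to the original $u_0$, and fix a time $t_1$ at which $\norm{W-\Psi}_X<\eta/2$. If $u$ has datum $\theta u_0$, then $u^\theta(x,t)=\theta^{-1}u(x,t/\theta)$ solves \eqref{eq:main} with $L/\theta$ in place of $L$. Since $\bar u\in C([0,t_1];H^7)$, the quantity $z=\norm{u^\theta-\bar u}_{H^6}$ obeys $\dot z\lesssim z+z^2+\theta^{-1}$, with $z(0)=0$. So $z(t_1)\lesssim1/\theta$ for large $\theta$. Passing from $u^\theta$ to $u$ multiplies $A$ by $\theta$ and leaves $W$ and $\lambda$ unchanged. The lemma follows.
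\end{proof}

\subsection{Proof of Theorem \ref{thm:disp}}
Let $\mathcal B$ be the set of $H^6$ data whose solution belongs to $\cO$ at some time. It is open by continuous dependence, and it contains the large multiples of every non-degenerate datum by Lemma \ref{lem:large}. By Lemmas \ref{lem:closure} and \ref{lem:physical}, all these solutions form a point shock.
\begin{enumerate}[label=(\roman*)]
\item \textbf{(Exact self-similarity).} Here $\ep$ tends to the unique zero $\ep_*$ of $h$, which does not depend on the datum. Apply Lemma \ref{lem:selfsim}.
\item \textbf{(The logarithmic law).} Here $\ep\sim(2\fb s)^{-1/2}$ and $A\sim(T_*-t)^{-1}$. Since $a\to1$ and $b\to\frac32$, we have $s\sim|\log(T_*-t)|\sim\frac23|\log\lambda|$. Therefore
\[
\lambda=(A\ep)^{-3/2}\sim(T_*-t)^{3/2}\big(2\fb|\log(T_*-t)|\big)^{3/4},\qquad A\lambda=\frac{\lambda^{1/3}}\ep\sim\lambda^{1/3}\Big(\frac{4\fb}3|\log\lambda|\Big)^{1/2}.
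\]
Lemma \ref{lem:selfsim} gives the profile. Lemma \ref{lem:physical}(c), in which now $\mathsf p_\pm=\mathsf q_\pm=1$, gives the cusp.\qed
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:diss}}
\begin{enumerate}[label=(\roman*)]
\item \textbf{(The profile).} By Lemma \ref{lem:q0} and \eqref{eq:Q}, the function $\ep h(\ep)=3\alpha-1+\ep P(W_\ep)$ has difference quotients comparable to $1$ on $[0,\ep_0]$. For small $\delta$ it has a unique zero $\ep_*=1/r_*\asymp1-3\alpha$. Define $U$ by \eqref{eq:U}.

\item \textbf{(The threshold).} For $\theta\ge\theta_0$, let $s=0$ correspond to the time $t_1/\theta$ of Lemma \ref{lem:large}. We follow the solution as long as $\ep<\ep_0$. Now $h(\ep)$ has the sign of $r_*-r$. By \eqref{eq:reduced}, the function $E=|r-r_*|-D$ satisfies
\begin{equation}\label{eq:E}
E_s\ge\tfrac12|h(\ep)|+d.
\end{equation}
Let $S_\pm$ be the set of $\theta\ge\theta_0$ for which $\pm(r-r_*)>D$ at some time. These sets are relatively open by continuous dependence. They are disjoint, because once $E>0$ the difference $r-r_*$ cannot vanish again.

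Since $r(0)\asymp\theta$ and $D\le D_0$, there is $C_2=C_2(u_0)$ such that $[\theta_0,r_*/C_2]\subset S_-$ and $[C_2r_*,\infty)\subset S_+$ when $r_*$ is large. The first interval is non-empty if $\alpha$ is close to $\frac13$. Let $\theta_*$ be the largest $\theta$ outside $S_+$. Then $\theta_*\asymp r_*$. Also $\theta_*\notin S_-$, because it is a limit of points of $S_+$.

For $\theta=\theta_*$ we thus have $|r-r_*|\le D\le D_0$ at all times. For large $r_*$ this keeps $\ep$ below $\ep_0$, so the solution is global in $s$. Since $E\le0$, \eqref{eq:E} gives $\int_0^\infty d\,ds<\infty$. By \eqref{eq:d}, $d_s$ is bounded above, so $d\to0$. Hence $r\to r_*$, and Lemma \ref{lem:selfsim} applies.

For $\theta>\theta_*$, the difference $r-r_*$ is eventually bounded below by a positive constant, and so is $|h(\ep)|$. By \eqref{eq:E}, $r\to\infty$. Lemma \ref{lem:energy}(b) gives $W\to\Psi$. Moreover $\ep_s/\ep\to3\alpha-1<0$, so $\ep$ is integrable. Since $(\log A^3\lambda^2)_s=3a-2b=O(\ep)$, we get $\lambda\sim C_\theta(T_*-t)^{3/2}$. Apply Lemma \ref{lem:selfsim} again.

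\item \textbf{(No convergence to $\Psi$).} We use only \eqref{eq:system} and Lemma \ref{lem:L}, which hold for each $\gamma\in[\frac23,1)$, and Lemma \ref{lem:q0}.

We claim that $G(\Psi)\not\equiv0$. At $W=\Psi$ we have $\ell_0=\ell_2=0$ by parity, and $y\Psi'=-\frac m3-\frac{2m}{3g}$. So
\[
G(\Psi)=-L\Psi+\big(\ell_1-\tfrac23\beta\big)m+\tfrac23\beta\,m/g.
\]
By \eqref{eq:kernel}, $|L\Psi|\lesssim|y|^{1/3-\gamma}$. If $G(\Psi)\equiv0$, this forces $\ell_1=\frac23\beta$. For $\gamma=\frac23$ that contradicts $P(\Psi)>0$. For $\gamma>\frac23$ we also get $\beta=0$, since $|m/g|\asymp|y|^{-1/3}$ at infinity. Then $L\Psi'\equiv0$, which is impossible as $0\ne\Psi'\in L^2$. This proves the claim. Fix $y_1$ with $G(\Psi)(y_1)\ne0$.

Suppose that functions as in (iii) exist. Near $T_*$, the function $W''$ has a simple zero that tends to $0$. After affine changes of $y$ and $W$ that tend to the identity, we may assume \eqref{eq:constraints}. The convergence persists, and \eqref{eq:system} holds. At $y_1$ it reads
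\[
\partial_sW(y_1,s)=o(1)+\ep\big(G(\Psi)(y_1)+o(1)\big).
\]
As $W(y_1,s)$ is bounded, $\int_0^s\ep\le C+\int_0^so(1)$. If $s$ stayed bounded, so would $\log A$, because $a=1+O(\ep)$. Hence $s\to\infty$ and $\int_0^s\ep=o(s)$.

If $\alpha>\frac13$, \eqref{eq:system} now gives $\log\ep=(3\alpha-1)s+o(s)\to\infty$. If $\alpha=\frac13$, then $P(W)\to P(\Psi)>0$, so $\ep$ is eventually increasing. Both conclusions contradict $\int_0^s\ep=o(s)$.\qed
\end{enumerate}

\subsection{Away From $\alpha=1/3$}
Our constructions need the equilibrium coupling to be small. For fractional KdV, \eqref{eq:Q} gives $\ep_*^2\sim(3\alpha-1)/\fb$ as $\alpha\downarrow1/3$. We have not computed $\delta$, and we do not follow the stable branch up to $\alpha=1/2$. The problem of \cite{OP} is therefore settled here only on $[1/3,1/3+\delta)$. For the fractal Burgers equation with $\alpha\ge1/3$, Theorem \ref{thm:diss} rules out $\Psi$, but it does not identify the stable singularity.

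\appendix
\section{Toolbox}
For $\frac12<\gamma<1$ and $\omega w\in H^1$, we define $L$ by the integral
\[
Lw(x)=\int K'(x-y)\big(w(y)-w(x)\big)\,dy.
\]
It converges at infinity because $\omega^\gamma\in L^2$. This definition annihilates constants, commutes with derivatives, and agrees with \eqref{eq:kernel} when $w'\in H^1$.

\begin{lemma}\label{lem:L}
Locally uniformly in $\gamma\in(\frac12,1)$,
\[
\norm{Lw}_{L^\infty}\lesssim\norm{w'}_{H^1},\qquad\norm{\omega Lw-L(\omega w)}_{L^2}\lesssim\norm{\omega w}_{L^2},\qquad\norm{\omega Lw}_{H^n}\lesssim\norm{\omega w}_{H^{n+1}}.
\]
\end{lemma}

\begin{proof}
The function $|x|^{-\gamma}$ belongs to $L^1+L^2$, which gives the first bound. Since $|\omega(x)-\omega(y)|\le\omega(x)\omega(y)|x-y|$,
\[
|\omega Lw-L(\omega w)|\lesssim\omega\cdot\big(|\cdot|^{-\gamma}*|\omega w|\big).
\]
The convolution is bounded in $L^2+L^\infty$ by $C\norm{\omega w}_{L^2}$, and $\omega\in L^2\cap L^\infty$. This gives the second bound. The third follows by applying the second to each derivative of $w$, since $L$ maps $H^1$ to $L^2$.
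\end{proof}

\section{The Burgers Profile and Its Integrals}\label{app:psi}
With $m=-\Psi(y)$ and $g=1+3m^2$ we have
\begin{equation}\label{eq:psi}
y=m+m^3,\qquad dy=g\,dm,\qquad\Psi'=-\frac1g,\qquad\frac32y+\Psi=\frac{mg}2,\qquad|\Psi^{(j)}|\lesssim_j\jb y^{1/3-j}.
\end{equation}
Thus $(\frac32y+\Psi)\partial_y=\frac12m\partial_m$. Since $\frac12m\partial_mg=g-1$, it follows that
\begin{equation}\label{eq:Am}
\cA\Big(\frac Zg\Big)=\frac{3Z-m\partial_mZ}{2g}.
\end{equation}
The substitution $z=m^2$ gives
\begin{equation}\label{eq:beta}
\int_\R|m+m^3|^{-p}\,m^{2j}\,dm=\Bet\Big(j+\frac{1-p}2,\ \frac{3p-1}2-j\Big)
\end{equation}
whenever the integral converges. For $j=0$ the left side is the pairing of $|y|^{-p}$ with $-\Psi'$. In that form the identity extends by analytic continuation to every $p>\frac13$ that is not an odd integer.

The next lemma is an instance of the classical relation between the area and the discriminant of a binary cubic form; see Bean \cite{Bean}.

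\begin{lemma}\label{lem:cubic}
For all $y\in\R$,
\[
-\big(|\cdot|^{-2/3}*\Psi'\big)(y)=\int_\R|m^3+m-y|^{-2/3}\,dm=\Bet\big(\tfrac16,\tfrac12\big)\big(1+\tfrac{27}4y^2\big)^{-1/6}.
\]
\end{lemma}

\begin{proof}
Let $Q_y(z_1,z_2)=z_1^3+z_1z_2^2-yz_2^3$. Substituting $z_1=mz_2$ shows that the integral is the area of $\{|Q_y|\le1\}$. The discriminant of $Q_y$ is $-(4+27y^2)<0$, so $Q_y$ is the product of a linear form and a definite quadratic form. Hence $Q_y=Q_0\circ S$ for some $S\in GL_2(\R)$. Composition with $S$ multiplies the area by $|\det S|^{-1}$ and the discriminant by $(\det S)^6$. Thus $|\det S|^6=1+\frac{27}4y^2$. The value at $y=0$ is given by \eqref{eq:beta}.
\end{proof}

\end{document}
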